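\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fl}[1]{\lfloor #1\rfloor}

\begin{document}

\title[Equal binary and ternary digit sums]{On the integers and primes with equal binary and ternary digit sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the number of integers $n\le X$ whose binary and ternary digits have the same sum is $X^{\eta+o(1)}$, where $\eta=0.9815\ldots$ is explicit. The previous lower bound had exponent $0.7924\ldots$. The proof adapts the construction of irregular points with large entropy to the pair of maps $\times2$, $\times3$, for which orbit segments cannot be glued by shadowing.

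With the same construction we show that infinitely many primes have equal binary and ternary digit sums, in fact more than $X^{0.9}$ of the primes up to $X$. This solves a problem of Spiegelhofer.
\end{abstract}

\maketitle

\section{Introduction}
Consider an integer $q\ge2$ and let $s_q(n)$ be the sum of the base $q$ digits of $n$. It is a Birkhoff sum for the map $x\mapsto qx \bmod 1$: if $n<q^k$ and $x=n/q^k$, then $s_q(n)=\sum_{h<k}\fl{q\{q^hx\}}$. Put
$$f(n)=s_2(n)-s_3(n).$$
A positive integer with $f(n)=0$ is called a \textit{collision}.

By the law of large numbers, $f(n)$ is close to $-0.1888\ldots\cdot\log n$ for almost all $n$. Hence collisions have density zero, and each of them requires an atypical Birkhoff average. Let us recall what is known about them.

The joint distribution of $s_2$ and $s_3$ near their means was found by Drmota \cite{Dr}. Deshouillers \emph{et al} \cite{DHLL} produced many $n$ with $|f(n)|\le0.1458\log n$, and La Bret\`eche, Stoll and Tenenbaum \cite{BST} showed that the ratios $s_2(n)/s_3(n)$ are dense in $(0,\infty)$. The folklore conjecture that there are infinitely many collisions was proved by Spiegelhofer \cite{Sp}, who found at least $X^{\log3/\log4-o(1)}$ of them up to $X$. Later, Drmota and Spiegelhofer \cite{DS} showed that $(s_2,s_3)$ attains almost every pair of values; see \cite{Je} for other bases. These works leave open the true growth exponent of the number of collisions.

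Our approach comes from the work of Dong, Oprocha and Tian \cite{DOT} on irregular points. They concatenate orbit segments taken from large separated sets of typical points, as provided by Katok's entropy formula \cite{Ka}. By changing the measure at suitable times they move the Birkhoff averages, and the size of the resulting Moran set is read off from the entropies. The shadowing property turns each concatenation into a true orbit. We use this scheme to move $f$ to zero, but we meet the following obstacle.

\begin{ex}
Each of the maps $\times2$ and $\times3$ has the shadowing property, but we need one point which follows prescribed orbits of both. Suppose that the leading binary digits of a number have been chosen. There are about $4^L$ pairs formed by a block of $L$ further binary digits and a block of ternary digits of the same scales. Only $O(2^L)$ of them can occur, and which ones occur depends on all the digits chosen so far.
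\end{ex}

In Lemma~\ref{glue} we obtain a substitute for shadowing from a theorem of Shmerkin \cite{Sh}. (Integers with special digits in several bases were built block by block, by other means, in \cite{EGRS,BC}.) Denote
$$\Phi(z)=\log_2(1+z)+\log_3(1+z^{-1}+z^{-2})-1,\qquad \eta=\min_{z>0}\Phi(z)=0.9815\ldots$$
Our first result is the following.

\begin{thm}\label{integers}
As $X\to\infty$,
$$\#\{n\le X: s_2(n)=s_3(n)\}=X^{\eta+o(1)}.$$
\end{thm}

The second result concerns primes. Mauduit and Rivat \cite{MR} proved the equidistribution of $s_q(p)$ in residue classes. Together with Drmota they obtained a local limit theorem in one base \cite{DMR1} and exponential sum estimates in two bases \cite{DMR2}. These results describe the bulk of the primes, whereas collisions are sparser by a power of $X$. In the remarks after \cite[Theorem~1.1]{Sp}, Spiegelhofer posed the problem of proving that infinitely many collisions are prime. We solve it.

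\begin{thm}\label{primes}
There are infinitely many primes $p$ with $s_2(p)=s_3(p)$. For all sufficiently large $X$, more than $X^{0.9}$ of them lie below $X$.
\end{thm}

\begin{rem}
We do not claim that the exponent $0.9$ is optimal. Several analytic ideas in the proof are borrowed. The passage from exponential sums to a local limit theorem for primes follows \cite{DMR1}. The method of moments for digits goes back to Bassily and K\'atai \cite{BK}, and was combined with Diophantine estimates for two bases in \cite{Dr,DS}. Removing blocks of digits by repeated shifts until a Gowers norm remains is an idea of Spiegelhofer \cite{Sp2}, and Lemma~\ref{gowers} is a variant of an estimate of Konieczny \cite{Ko}.
\end{rem}

\section{Preliminaries}
\subsection{Notions and notations}
We write $e(x)=e^{2\pi ix}$, and $\|x\|$ for the distance from $x$ to $\Z$. The von Mangoldt function is $\Lambda$. The average over an interval of integers $I$ is $\E_I$. The letters $c,C$ denote positive constants which may change from line to line. Put
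$$\gamma=\log_32,\qquad \kappa=\gamma-\tfrac12>0,\qquad k(\ell)=\fl{\gamma\ell}.$$
If the last $\ell$ binary digits and the last $k(\ell)$ ternary digits of $n$ are replaced by their mean values, then $f(n)$ becomes
$$V_\ell(n)=s_2(\fl{n/2^\ell})+\ell/2-s_3(\fl{n/3^{k(\ell)}})-k(\ell).$$

\begin{defn}
An interval $I$ of positive integers is \emph{$L$-balanced of level $\ell$} if $|I|=2^{\ell-L}$, both $\fl{n/2^\ell}$ and $\fl{n/3^{k(\ell)}}$ are constant on $I$, and $|V_\ell|\le2L$ on $I$.
\end{defn}

\subsection{Invariant measures}\label{measures}
For $z>0$ let $\mu_z$ be the measure on $\R/\Z$ with independent binary digits, distributed proportionally to $(1,z)$. Let $\nu_z$ be the measure with independent ternary digits, distributed proportionally to $(1,z^{-1},z^{-2})$. The mean digits are $e_2=z/(1+z)$ and $e_3=(z+2)/(z^2+z+1)$. Let $d_2$ and $d_3$ be the entropies of these measures divided by $\log2$ and $\log3$, respectively. Define
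$$v(z)=e_2-\gamma e_3,\qquad D(z)=d_2+d_3-1.$$
Direct calculation gives $z\Phi'(z)=v(z)/\log2$ and $D(z)=\Phi(z)-v(z)\log_2z$. The function $v$ is strictly increasing and $v(1)<0<v(3/2)$. So $\Phi$ attains its minimum at the zero $z_0\in(1,3/2)$ of $v$, and $D(z_0)=\eta$.

\subsection{Lines and words}
For $\lambda\in[1,3)$ and $n\ge0$ let $m(\lambda,n)$ be the integer $m$ for which
$$T^n\lambda:=\lambda3^m/2^n\in[1,3).$$
In the coordinate $\log_3\lambda$, the map $T$ is the irrational rotation by $-\gamma$. We have $2^n/3<3^m<3\cdot2^n$ and $m(\lambda,n+n')=m(\lambda,n)+m(T^n\lambda,n')$.

A \textit{$(\lambda,n)$-word} is a pair of integers $(a,b)$ with $0\le a<2^n$ and $0\le b<3^{m(\lambda,n)}$, viewed as a binary string and a ternary string. A $(\lambda,Kn)$-word is a concatenation of $(T^{in}\lambda,n)$-words, $0\le i<K$. The words met by the line $y\mapsto t+\lambda y$, where $t\in[0,1)$, form the set
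$$\cL_n(\lambda,t)=\big\{\big(\fl{2^ny},\fl{3^{m(\lambda,n)}\{t+\lambda y\}}\big):y\in[0,1)\big\}.$$

\subsection{Three known theorems}
Let $S$ be an irrational rotation of the circle and $0<\rho<1$. Let $\Delta(x)$ be probability measures on a fixed bounded interval, supported on a bounded number of points and depending on $x$ in a piecewise continuous way. Let $\eta_x$ be the law of $\sum_{i\ge0}\rho^iU_i$, where the $U_i$ are independent with laws $\Delta(S^ix)$. We say that \textit{exponential separation} holds if for a.e.\ $x$ there is $C$ such that, for infinitely many $K$, different values of $(U_0,\dots,U_{K-1})$ give sums $\sum_{i<K}\rho^iU_i$ at distance at least $\rho^{CK}$.

\begin{thm}[Shmerkin]\label{shmerkin}
Assume that exponential separation holds, that every $\eta_x$ is non-atomic, and that for a.e.\ $x$ all atoms of $\Delta(x)$ have mass at most $\rho$. Then for every $\eps>0$ there is $C$ such that $\eta_x([y-r,y+r])\le Cr^{1-\eps}$ for all $x,y$ and $0<r\le1$.
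\end{thm}
Indeed, by \cite[Theorem~1.11]{Sh} (see also \cite[\S1]{CS}) the $L^q$ dimension of $\eta_x$ equals $1$ for every $q>1$, and the limit defining it is uniform in $x$. It remains to take $q$ large.

The next statement is a special case of \cite[Theorem~2]{Ev}, which rests on the $p$-adic subspace theorem.

\begin{thm}[Evertse]\label{evertse}
For $j\ge1$ and $\eps>0$ there is $c>0$ with the following property. Let $x_i=h_i2^{a_i}3^{b_i}$, $1\le i\le j$, with integers $a_i,b_i\ge0$ and $|h_i|\le H$. If no nonempty subsum of the $x_i$ vanishes, then $|x_1+\dots+x_j|\ge cH^{-j}\max_i|x_i|^{1-\eps}$.
\end{thm}

Finally we need Huxley's theorem \cite{Hu}; for the error term, in a wider range, see \cite[Corollary~1.3]{GM}.

\begin{thm}\label{huxley}
For fixed $\eps>0$ and $x^{7/12+\eps}\le y\le x^{0.99}$ we have
$$\sum_{x<n\le x+y}\Lambda(n)=y+O\big(y\exp(-(\log x)^{1/4})\big).$$
\end{thm}

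\section{Some auxiliary lemmas}
We start with an upper bound for the mass of the words met by a line. The argument follows \cite{Sh}. It is important for us that the two coordinates need not be independent (compare \cite{JR}).

\begin{lem}\label{tube}
Fix $n\ge1$ and put $\rho=2^{-n}$. Let $P_\lambda$ be probabilities on $(\lambda,n)$-words, piecewise constant in $\lambda$, which give mass at most $\rho$ to every word. Let $P^K_\lambda=\prod_{i<K}P_{T^{in}\lambda}$. Then for every $\eps>0$ there is $C$ such that for all $\lambda,t,K$,
$$P^K_\lambda(\cL_{Kn}(\lambda,t))\le C\rho^{K(1-\eps)}.$$
\end{lem}
\begin{proof}
Let $S=T^n$ and let $\Delta(\lambda)$ be the law of $\rho(b/S\lambda-a)$ under $P_\lambda$. Then $\eta_\lambda$ is the law of $Z/\lambda-Y$, where the binary expansion of $Y$ and the ternary expansion of $Z$ are formed by independent words with laws $P_{S^i\lambda}$.

For all but finitely many $\lambda$, different words give different atoms of $\Delta(\lambda)$, so these atoms have mass at most $\rho$. Along each orbit of $S$ this fails only finitely often. Hence every $\eta_\lambda$ is non-atomic, by L\'evy's criterion for infinite convolutions.

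The $K$-th partial sum corresponding to a $(\lambda,Kn)$-word $(A,B)$ is $\rho^K(B/S^K\lambda-A)$. There are $O(\rho^{-2K})$ nonzero differences $(A',B')$ of such words. For each of them, the set of $\lambda$ with $|B'/S^K\lambda-A'|<\rho^{3K}$ has Haar measure $O(\rho^{3K})$. Exponential separation follows from the Borel--Cantelli lemma, so Theorem~\ref{shmerkin} applies.

Suppose that the first $K$ blocks of $(Y,Z)$ form a word of $\cL_{Kn}(\lambda,t)$. Then $|Y-y|\le\rho^K$ and $|Z-(t+\lambda y-i)|\le3\rho^K$ for some $y\in[0,1)$ and $i\in\{0,1,2,3\}$. Thus $Z/\lambda-Y$ is within $4\rho^K$ of one of the four points $(t-i)/\lambda$, and the lemma follows.
\end{proof}

The next lemma plays the role of the shadowing property. Whatever digits have been chosen, it provides many continuations which increase $f$ at the rate predicted by $\mu_z$ and $\nu_z$.

\begin{lem}\label{glue}
Let $v=v(z)$ and $D=D(z)>0$. For every $\eps>0$ there are arbitrarily large $L$ with the following property. For all $\lambda,t$ there are at least $2^{(D-\eps)L}$ integers $a\in[0,2^L)$ such that
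$$s_2(a)-s_3(b)\ge(v-\eps)L\quad\text{whenever }(a,b)\in\cL_L(\lambda,t).$$
\end{lem}
\begin{proof}
We take $\eps<D/8$ and prove the statement with $8\eps$ in place of $\eps$.

\textbf{Step 1}. \textit{Large sets of typical words.}
Since $\nu_z$ has no atoms, there is a Lipschitz function $u\colon\R/\Z\to[0,2]$ with $u(x)\ge\fl{3\{x\}}$ and $\int u\,d\nu_z<e_3+\eps$. Let $C_u$ be its Lipschitz constant and $u_m(x)=\sum_{h<m}u(3^hx)$. Summing geometric series, we get
\begin{equation}\label{lip}
|u_m(x)-u_m(x')|\le C_u3^m\|x-x'\|,\qquad |u_m(x+i3^{-h})-u_m(x)|\le C_u
\end{equation}
for integers $|i|\le2$ and $h\ge1$. The \textit{score} of a $(\lambda,n)$-word $(a,b)$ is $s_2(a)-u_m(b/3^m)$, where $m=m(\lambda,n)$.

Fix a large $n_0$. By the ergodic theorem and the Shannon--McMillan--Breiman theorem, at least $2^{(d_2-\eps)n_0}$ binary strings of length $n_0$ have digit sum at least $(e_2-\eps)n_0$. Likewise, using \eqref{lip}, for each of the two values of $m=m(\lambda,n_0)$ there are at least $2^{(d_3-\eps)n_0}$ ternary strings of length $m$ on whose cylinders $u_m\le(\gamma e_3+2\eps)n_0$. Let $\Omega(\lambda)$ be the product of these two sets.

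For a multiple $n$ of $n_0$, let $\Omega_n(\lambda)$ consist of all concatenations of words from the sets $\Omega(T^{in_0}\lambda)$, $i<n/n_0$. Then $|\Omega_n(\lambda)|\ge2^{(1+D-2\eps)n}$, and each element has score at least $(v-3\eps)n$. Lemma~\ref{tube} applies to the uniform measures on the sets $\Omega(\lambda)$ and gives, uniformly in $\lambda$ and $t$,
\begin{equation}\label{spread}
|\Omega_n(\lambda)\cap\cL_n(\lambda,t)|\le2^{-n+o(n)}|\Omega_n(\lambda)|.
\end{equation}

\textbf{Step 2}. \textit{Most lines have many continuations.}
Write $m=m(\lambda,n)$ and $\lambda'=T^n\lambda$. For $0\le j<3^m$ put
$$b(j,a)=(j+\fl{\lambda'a})\bmod3^m,\qquad N(j)=\#\{a:(a,b(j,a))\in\Omega_n(\lambda)\}.$$
Then $\sum_jN(j)=|\Omega_n(\lambda)|$. Since $(a,b(j,a))\in\cL_n(\lambda,j/3^m)$, each $N(j)$ is bounded by \eqref{spread}. Therefore the set $E$ of those $j$ for which $N(j)\ge\frac123^{-m}|\Omega_n(\lambda)|$ has density at least $2^{-o(n)}$.

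Let $d(j)$ be the least number of ternary digits of $j$ which must be changed to reach $E$, and let $\bar d$ be its mean. The bounded differences inequality \cite{Mc} shows that the density of $E=\{d=0\}$ is at most $\exp(-2\bar d^2/m)$. So $\bar d=o(n)$, and $C_ud(j)\le\eps n$ for all but a proportion $o(1)$ of the $j$.

Put $R=\lceil2^{(D-3\eps)n}\rceil$. Call $j$ \textit{good} for $\lambda$ if at least $R$ of the words $(a,b(j,a))$ have score at least $(v-4\eps)n$, and \textit{bad} otherwise. By the second inequality in \eqref{lip}, if $n$ is large and $C_ud(j)\le\eps n$, then $j$ is good. Let $\Theta=40^{1/\eps}$. Fix $n$ so large that $R\ge3\Theta$, $5C_u\le\eps n$, $m\le n$, and the proportion of bad $j$ is at most $1/\Theta$ for every $\lambda$.

For each $\lambda,j$ select a set $\mathcal A(\lambda,j)$ of exactly $R$ integers in $[0,2^n)$. If $j$ is good, they are taken with score at least $(v-4\eps)n$; otherwise they are arbitrary. The numbers $m$ and $\fl{\lambda'a}$ are piecewise constant in $\lambda$, so we can make the selection piecewise constant.

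\textbf{Step 3}. \textit{Concatenation.}
Given $\lambda,t$ and $K$, put $\lambda_i=T^{in}\lambda$, $m_i=m(\lambda_i,n)$ and $t_0=t$. A \textit{path} is a sequence $(a_0,\dots,a_{K-1})$ obtained from the rule
$$j_i=\fl{3^{m_i}t_i},\qquad a_i\in\mathcal A(\lambda_i,j_i),\qquad t_{i+1}=\{3^{m_i}t_i+\lambda_{i+1}a_i\}.$$
There are $R^K$ paths. Let $\beta$ be the number of indices $i<K$ for which $j_i$ is bad for $\lambda_i$.

Let the binary expansion of $y\in[0,1)$ begin with a path, and put $y_i=\{2^{in}y\}$. By induction, $x_i:=3^{m(\lambda,in)}(t+\lambda y)\equiv t_i+\lambda_iy_i\pmod1$. Consequently
\begin{equation}\label{trace}
3^{m_i}x_i\equiv b(j_i,a_i)+\delta_i\pmod{3^{m_i}},
\end{equation}
where $\delta_i=\{3^{m_i}t_i\}+\{\lambda_{i+1}a_i\}+\lambda_{i+1}y_{i+1}\in[0,5)$.

We claim that most paths have $\beta\le\eps K$. To see this, define new probabilities $P_\lambda$ as follows. Choose $j$ with probability proportional to $\Theta$ if it is bad and to $1$ if it is good; the normalizing sum lies in $[3^m,2\cdot3^m]$. Then choose $a\in\mathcal A(\lambda,j)$ and $\delta\in\{0,\dots,4\}$ uniformly and independently, and output the word $(a,(b(j,a)+\delta)\bmod3^m)$. The word and $\delta$ determine $j$. So every word has mass at most $\Theta/(3^mR)\le\rho=2^{-n}$, and Lemma~\ref{tube} applies.

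To a path assign the word of $\cL_{Kn}(\lambda,t)$ given by $y=\sum_{i<K}a_i\rho^{i+1}$. Different paths give different words. By \eqref{trace}, the $P^K_\lambda$-mass of this word is at least
$$\Theta^\beta\prod_{i<K}\frac1{10\cdot3^{m_i}R}\ge\frac{\Theta^\beta\rho^K}{3(10R)^K}.$$
By Lemma~\ref{tube} with $1/n$ in place of $\eps$, these masses sum to at most $C(2\rho)^K$. Thus the mean of $\Theta^\beta$ over all paths is at most $3C\cdot20^K$. The proportion of paths with $\beta>\eps K$ is then at most $3C\cdot2^{-K}$, where $C$ does not depend on $\lambda,t,K$. This proves the claim.

Take $K$ large and $L=Kn$. At least $R^K/2\ge2^{(D-4\eps)L}$ paths have $\beta\le\eps K$. Let $y$ begin with such a path. The $i$-th block of ternary digits of $\{t+\lambda y\}$ has sum at most $u_{m_i}(x_i)$. By \eqref{lip} and \eqref{trace}, a good block therefore contributes at least $(v-5\eps)n$ to $s_2(a)-s_3(b)$. A bad block contributes at least $-2n$. Since $v\le1$, the total is at least $(v-8\eps)L$.
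\end{proof}

Lemma~\ref{glue} will lead to balanced intervals. The remaining lemmas serve to find exact zeros of $f$ in them. From now on $|\alpha|\le1/2$, $w$ is a positive even integer and $W=2^w$.

\begin{lem}\label{gowers}
Let $d\ge1$. Let $x$ and $b_j^0,b_j^1$, $1\le j\le d$, be independent random integers, each uniform on $[0,W)$ or on $[0,\sqrt W)$. Put $|\omega|=\sum_j\omega_j$ and
$$\Sigma=\sum_{\omega\in\{0,1\}^d}(-1)^{|\omega|}s_2(z_\omega\bmod W),\qquad z_\omega=x+\sum_jb_j^{\omega_j}.$$
Then $|\E\,e(\alpha\Sigma)|\le Ce^{-c\alpha^2w}$, where $c,C$ depend only on $d$.
\end{lem}
\begin{proof}
Fix $k$ with $2^k>d$. Among the lowest $w/2$ binary positions take $\fl{w/(4k+4)}$ disjoint blocks of length $2k+2$. Call a block \textit{marked} if all the variables have zeros in its lower $k$ positions, while in its upper $k+2$ positions every $b_j^0$ reads $0$, every $b_j^1$ reads $1$, and $x$ reads $2^{k+\iota}-d$ for some $\iota\in\{0,1\}$. Blocks are marked independently, with a probability $c_0>0$ depending only on $d$.

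In the addition giving $z_\omega$, the lower part of a marked block absorbs the incoming carry, and no carry leaves the block. Hence the upper part of the block in $z_\omega$ reads $2^{k+\iota}-d+|\omega|$, and no other digit depends on $\iota$. Changing $\iota$ from $0$ to $1$ raises the digit sum by $1$ if $|\omega|<d$, and preserves it if $|\omega|=d$. So it changes $\Sigma$ by $\pm1$.

Condition on the set of marked blocks and on all digits outside them. The values $\iota$ are then independent and uniform, so each marked block gives a factor of modulus $\cos\pi\alpha$. Therefore
$|\E\,e(\alpha\Sigma)|\le(1-c_0+c_0\cos\pi\alpha)^{\fl{w/(4k+4)}}$.
\end{proof}

\begin{lem}\label{correlation}
Let $1\le M\le W^{400}$, $Z\ge W^{18}$, $R\ge W$ and $\phi(n)=e(\alpha f(n))$. Let $m,m'$ run over the odd integers in $[M,2M)$, and $J$ over the intervals of at most $Z$ positive integers. Then, with absolute constants:
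\begin{enumerate}[(i)]
\item if $\chi$ is the indicator of the odd or of the even integers, then
$$\sum_m\max_J\Big|\sum_{n\in J}\chi(n)\phi(mn)\Big|\ll MZe^{-c\alpha^2w};$$
\item if $\chi$ is the indicator of the odd integers, then
$$\sum_m\ \sum_{\substack{m'=m+Wr\\ |r|\le R}}\max_J\Big|\sum_{n\in J}\chi(n)\phi(mn)\overline{\phi(m'n)}\Big|\ll MRZe^{-c\alpha^2w}.$$
\end{enumerate}
\end{lem}
\begin{proof}
We may assume that $W$ is large.

\textbf{Step 1}. \textit{Cutting the expansions.}
For each $q\in\{2,3\}$ choose powers $Q_0<\dots<Q_s$ of $q$, called \textit{cuts}, as follows. Take $Q_0\in[W^{14},qW^{14})$, let $Q_i/Q_{i-1}$ be the largest power of $q$ not exceeding $W$, and stop at the first $Q_s\ge2MW^3$. Then $s=O(1)$ and
\begin{equation}\label{cut}
s_q(a)=s_q(a\bmod Q_0)+\sum_{i=1}^ss_q\Big(\Big\lfloor\frac{a\bmod Q_i}{Q_{i-1}}\Big\rfloor\Big)+s_q(\fl{a/Q_s}).
\end{equation}
For $q=2$ we split the first term further, separating $s_2(a\bmod W^2)$.

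If $M<W^{10}$, then $s=0$ in both bases and we call every $m$ \textit{regular}. Otherwise we call $m$ regular if
$$\|lm/Q\|\ge W^{-10}\quad\text{for all cuts }Q\text{ and all integers }1\le l\le W^4.$$
In this case $\xi=l/Q$ lies between $1/(3MW^4)$ and $W^{-10}$. So for given $l,Q$ the inequality fails for at most $(M\xi+2)(2W^{-10}/\xi+1)\ll MW^{-6}$ values of $m$. Hence there are $O(MW^{-2})$ irregular values, and their contribution to both sums is acceptable.

Fix regular $m,m'$, and let $\tilde m$ stand for either of them. Apply \eqref{cut} to $\tilde mn$. The summand becomes a product $G_0(n)G_1(n)\cdots G_d(n)$, where $d=O(1)$ does not depend on $m,m'$. Here $G_0$ collects $\chi$ and the terms $s_2(\tilde mn\bmod W^2)$, and each other factor comes from one of the remaining terms.

\textbf{Step 2}. \textit{A family of shifts for each factor.}
For $0\le b<\sqrt W$ let $h_b\in[0,W^2)$ solve $mh_b\equiv Wb\pmod{W^2}$. Then $W$ divides $h_b$, so also $m'h_b\equiv Wb\pmod{W^2}$. We claim that for each $j\ge1$ and each $b$ there is $h=h_j(b)\in[0,W^{17}]$ with $h\equiv h_b\pmod{W^2}$ such that
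\begin{equation}\label{invariant}
G_j(n+h)=G_j(n)
\end{equation}
for all but $O(ZW^{-1/2})$ values of $n$ in any interval of length $Z$. There are four cases.

(a) \textit{The term $s_3(\tilde mn\bmod Q_0)$.} By the Chinese remainder theorem we can take $h<W^2Q_0$ divisible by $Q_0$. There are no exceptions.

(b) \textit{The binary digits between $W^2$ and $Q_0$.} Take $h<Q_0$ with $\tilde mh\equiv Wb\pmod{Q_0}$. An exception requires $(\tilde mn\bmod W^2)\ge W^2-W^{3/2}$. Since $\tilde m$ is odd, this holds for a proportion $W^{-1/2}$ of the residues $n$ modulo $W^2$.

(c) \textit{The digits between $Q_{i-1}$ and $Q_i$.} By Dirichlet's theorem and regularity, there is $l\le W^2$ with $W^{-10}\le\|lW^2\tilde m/Q_i\|\le W^{-2}$. Thus some $h=h_b+l'lW^2$ with $0\le l'\le W^{10}$ satisfies $\|\tilde mh/Q_i\|\le W^{-2}$. Modulo $Q_i$, the shift moves $\tilde mn$ by at most $Q_{i-1}/W$. So an exception requires $\|\tilde mn/Q_{i-1}\|\le1/W$.

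To count such $n$, choose in the same way $l_1\le W$ with $\zeta=\|l_1\tilde m/Q_{i-1}\|\in[W^{-10},W^{-1}]$. Along a residue class modulo $l_1$, the point $\tilde mn/Q_{i-1}$ moves around the circle in steps of length $\zeta$. Hence there are
$O\big(l_1(Z\zeta/l_1+1)/(W\zeta)\big)=O(Z/W+W^{10})$ exceptions.

(d) \textit{The term $s_q(\fl{\tilde mn/Q_s})$.} Take $h=h_b<W^2$. The jumps of $\fl{\tilde mn/Q_s}$ are at least $W^3$ apart, so there are $O(Z/W+W^2)$ exceptions.

\textbf{Step 3}. \textit{Removing the factors.}
Shift $n$ by $\sum_jh_j(b_j)$. This changes the sum over $J$ by $O(W^{17})$. By \eqref{invariant}, with an error $O(ZW^{-1/2})$ we can delete $h_j(b_j)$ from the argument of $G_j$, for every $j\ge1$. Now the $j$-th factor does not depend on $b_j$. Average over $b_1,\dots,b_d\in[0,\sqrt W)$ and, for each $n$, apply the Cauchy--Schwarz inequality once for each $b_j$. We get
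$$\Big|\sum_{n\in J}\prod_{j=0}^dG_j(n)\Big|\le\sum_{n\in J}\Gamma(n)^{2^{-d}}+O(ZW^{-1/2}),$$
where, with $\mathcal C$ denoting complex conjugation,
$$\Gamma(n)=\E_{b^0,b^1}\prod_{\omega\in\{0,1\}^d}\mathcal C^{|\omega|}G_0\Big(n+\sum_jh_j(b_j^{\omega_j})\Big)\ge0.$$
The function $\Gamma$ has period $W^2$. By H\"older's inequality the sum on the right is $O(Z\bar\Gamma^{2^{-d}})$, where $\bar\Gamma$ is the mean of $\Gamma$.

Put $g(x)=e(\alpha s_2(x\bmod W))$ and $x(n)=\fl{mn/W}\bmod W$. If $n$ is uniform modulo $W^2$, then $x(n)$ and $n\bmod W$ are independent and uniform. A shift by $h_j(b)$ preserves $n\bmod W$ and adds $b$ to $x(n)$.

In case (i) we have $G_0(n)=\chi(n)g(mn)g(x(n))$. So $\bar\Gamma\ll e^{-c\alpha^2w}$ by Lemma~\ref{gowers}, and (i) follows.

In case (ii) the last $w$ binary digits of $mn$ and $m'n$ agree, and
$$G_0(n)=\chi(n)g(x(n))\overline{g(x(n)+rn)}.$$
Thus $\bar\Gamma$ is given by a nonnegative expression depending only on $r\bmod W$. If $n$ is odd and $r$ is uniform modulo $W$, then so is $rn$. Hence the mean of this expression over $r$ is $O(e^{-c\alpha^2w})$, by Lemma~\ref{gowers} with $d+1$ in place of $d$ and with $b^0_{d+1},b^1_{d+1}$ uniform on $[0,W)$. Since $R\ge W$, H\"older's inequality in $r$ gives (ii).
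\end{proof}

Fix $L$ and let $I$ be $L$-balanced of level $\ell$. Implied constants may now depend on $L$. Put $\psi_q(x)=\fl{q\{x\}}-(q-1)/2$ and, for real $0\le a<b\le\ell$,
$$f_{a,b}(n)=\sum_{2^a<2^h\le2^b}\psi_2(n/2^h)-\sum_{2^a<3^h\le2^b}\psi_3(n/3^h).$$
Then $f=V_\ell+f_{0,\ell}$. For $n$ uniform in $I$, each of the residues $n\bmod2^\ell$ and $n\bmod3^{k(\ell)}$ has density at most $2^L$ with respect to the uniform distribution. Hoeffding's inequality, applied in each base separately, gives
\begin{equation}\label{moments}
(\E_I|f_{a,b}|^j)^{1/j}\ll\sqrt{j(b-a+1)}\qquad(j\ge1).
\end{equation}

Let $H=2^{\fl{\ell^{1/5}}}$. Define $F_{a,b}$ like $f_{a,b}$, with each $\psi_q$ replaced by its Fej\'er mean of degree less than $H$. This mean is bounded by $1$, has no constant term, and differs from $\psi_q(x)$ by $O(\min(1,1/(H\|qx\|)))$. Averaging the last bound, we get
\begin{equation}\label{fejer}
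\E_I|f_{a,b}-F_{a,b}|^j\ll(4\ell)^jH^{-1/2}\qquad(j\ge1,\ 2^a\ge H).
\end{equation}
The absolute values of the coefficients of the trigonometric polynomial $F_{a,b}$ sum to $O(\ell\log H)$, which is at most $\ell^2$ for large $\ell$.

\begin{lem}\label{local}
Let $\sigma^2=\frac14+\frac23\gamma$. Uniformly over $L$-balanced intervals $I$ of level $\ell\to\infty$,
$$\E_I1_{\{f=0\}}=\frac{1+o(1)}{\sqrt{2\pi\sigma^2\ell}}.$$
\end{lem}
\begin{proof}
We first show that $f/\sqrt\ell$ converges in law to the centered Gaussian of variance $\sigma^2$. Fix a small $\eps>0$ and put $F=F_{\eps\ell,(1-\eps)\ell}$. By \eqref{moments} and \eqref{fejer}, $\E_I|f-F|^2\ll\eps\ell+1$. So it suffices to show that each moment of $F/\sqrt\ell$ tends to the corresponding moment of the centered Gaussian of variance $(1-2\eps)\sigma^2$.

Let $F^*$ be obtained from $F$ by replacing $n$ with $x$ in the binary terms and with $y$ in the ternary terms. Here $x,y$ are independent and uniform on the real intervals $[0,2^\ell)$ and $[0,3^{k(\ell)})$. As in \eqref{fejer}, $F^*$ differs by $o(1)$ in every fixed $L^j$ norm from a sum of independent centered digits. Hence $F^*/\sqrt\ell$ has the required limiting moments.

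Fix $j$ and expand $F^j$. Every term has a frequency $\xi=\xi_2+\xi_3$, where $\xi_q$ is a sum of numbers $l/q^h$ with $0<|l|<H$ and $2^{\eps\ell}<q^h\le2^{(1-\eps)\ell}$. There are $j$ summands in total, so $|\xi_q|<1/4$ for large $\ell$. Since $\Z[1/2]\cap\Z[1/3]=\Z$, we have $\xi=0$ exactly when $\xi_2=\xi_3=0$. These terms add up to $\E(F^*)^j$.

If $\xi\ne0$, delete a maximal vanishing subsum and multiply the rest by $2^\ell3^{k(\ell)}$. The summands become integers of size at most $4^\ell$. Theorem~\ref{evertse}, with $\eps/8$ in place of $\eps$, gives
$$|\xi|\ge cH^{-j}4^{-\eps\ell/8}2^{-(1-\eps)\ell}\ge2^{-(1-\eps/2)\ell}$$
for large $\ell$. Then $\E_Ie(\xi n)\ll2^{-\eps\ell/2}$. Thus $\E_IF^j-\E(F^*)^j\ll\ell^{2j}2^{-\eps\ell/2}$, and the convergence in law follows.

Next apply Lemma~\ref{correlation}(i) to both parities, with $M=1$, $Z=|I|$ and the largest admissible $W$. We obtain
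\begin{equation}\label{decay}
|\E_Ie(\alpha f)|\ll e^{-c\alpha^2\ell}\qquad(|\alpha|\le1/2).
\end{equation}
In the identity $\E_I1_{\{f=0\}}=\int_{-1/2}^{1/2}\E_Ie(\alpha f)\,d\alpha$ substitute $\alpha=\tau/\sqrt\ell$. Dominated convergence completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{integers}}
Both main results rest on the following construction. We follow $\mu_z$ and $\nu_z$ until $V_\ell$ reaches zero, and then switch to the Lebesgue measure by leaving the remaining digits free.

\begin{thm}\label{moran}
Let $z$ be such that $v=v(z)>0$ and $D=D(z)>0$, and put $\theta=\kappa/(\kappa+v)$. For every $\eps\in(0,1-\theta)$ there is $L$ such that, for all large $N$, the interval $[2^N,2^{N+1})$ contains a family of disjoint $L$-balanced intervals with the following properties:
\begin{enumerate}[(i)]
\item each of them has length at least $2^{(1-\theta-\eps)N}$;
\item their total length is at least $2^{(1-\theta(1-D)-\eps)N}$.
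\end{enumerate}
\end{thm}
\begin{proof}
Let $\eps_1>0$ be small in terms of $\eps$ and $z$. Take $L\ge1/\eps_1$ from Lemma~\ref{glue} for $\eps_1$, so large that $2^{(D-\eps_1)L}-3\ge R:=\lceil2^{(D-2\eps_1)L}\rceil$.

\textbf{Step 1}. \textit{A tree of intervals.}
The root is $[2^N,2^{N+1})$. Let $J=[A2^\ell,(A+1)2^\ell)$ be a node with $\ell\ge L$. Put $\lambda=2^\ell/3^{k(\ell)}\in[1,3)$ and $t=\{A\lambda\}$. Then
$$m:=m(\lambda,L)=k(\ell)-k(\ell-L).$$
Write $n\in J$ as $n=(A+y)2^\ell$, so that $\{n/3^{k(\ell)}\}=\{t+\lambda y\}$. The word $(a,b)\in\cL_L(\lambda,t)$ given by $y$ consists of the binary digits of $n$ in positions $[\ell-L,\ell)$ and the ternary digits of $n$ in positions $[k(\ell-L),k(\ell))$. Hence
$$V_{\ell-L}(n)-V_\ell(n)=s_2(a)-s_3(b)-L/2+m.$$

Each $a$ provided by Lemma~\ref{glue} determines a dyadic subinterval of $J$ of length $2^{\ell-L}$. At most three of these contain a multiple of $3^{k(\ell)}$. We select $R$ of the others as the children of $J$. On a child $I$, both $\fl{n/2^\ell}$ and $\fl{n/3^{k(\ell)}}$ are constant, so $V_\ell$ has a constant value $V(I)$. Moreover,
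\begin{equation}\label{increment}
(v+\kappa-2\eps_1)L\le V_{\ell-L}(n)-V(I)\le2L\qquad(n\in I).
\end{equation}
In particular, these bounds hold for $V(I')-V(I)$ whenever $I'$ is a child of $I$.

\textbf{Step 2}. \textit{Stopping.}
In the first generation $V(I)=-\kappa N+O(1)$. Stop each branch at its first node with $V(I)\ge0$. By \eqref{increment}, this node is $L$-balanced, and its generation $g(I)$ satisfies
$$g(I)L\le\frac{\kappa N}{v+\kappa-2\eps_1}+O(L)\le(\theta+\eps/2)N.$$
In particular every branch stops before the digits run out. The stopped nodes are disjoint and have lengths $2^{N-g(I)L}$, which gives (i).

Every node before stopping has $R$ children, so $\sum_IR^{-g(I)}=1$, the sum being over the stopped nodes. Therefore
$$\sum_I|I|\ge2^N\min_I(R2^{-L})^{g(I)}\ge2^{N-(\theta+\eps/2)(1-D+2\eps_1)N}.$$
This gives (ii) when $\eps_1\le\eps/4$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{integers}}]
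Take $z$ slightly larger than $z_0$, and $N$ with $2^{N+1}\le X<2^{N+2}$. By Lemma~\ref{local}, each interval $I$ from Theorem~\ref{moran} contains $\gg|I|/\sqrt N$ collisions. So for large $X$ there are at least $X^{1-\theta(1-D)-2\eps}$ collisions up to $X$. As $z$ decreases to $z_0$, we have $\theta\to1$ and $D\to\eta$. This proves the lower bound.

For the upper bound, let $P_\lambda$ be the law on $(\lambda,n)$-words induced by $\mu_{z_0}\times\nu_{z_0}$. Since $1<z_0<3/2$, each word has mass at most $(3/5)^n(9/19)^{m(\lambda,n)}$. As $3/5<2^{-1/2}$ and $9/19<3^{-1/2}$, we can fix $n$ so that this is at most $2^{-n}$.

Let $N=Kn$, $k=k(N)$ and $\lambda=2^N/3^k$. An integer $0\le a<2^N$ gives the word $(a,b)\in\cL_N(\lambda,0)$, where $b=a\bmod3^k$ and $s_3(b)\le s_3(a)$. If $a$ is a collision, then
$$P^K_\lambda(a,b)=z_0^{s_2(a)-s_3(b)}(1+z_0)^{-N}(1+z_0^{-1}+z_0^{-2})^{-k}\ge2^{-(1+\eta)N}.$$
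By Lemma~\ref{tube}, there are $O(2^{(\eta+\eps)N})$ collisions below $2^N$, for every $\eps>0$. Since $n$ is fixed, the upper bound follows for all $X$.
\end{proof}

\section{Proof of Theorem~\ref{primes}}
We need two estimates for exponential sums over primes in short intervals.

\begin{lem}\label{primesums}
Fix $0<\delta<1/24$, and let $I\subset[X/2,X]$ be an interval of $Y\ge X^{19/24+\delta}$ integers.
\begin{enumerate}[(i)]
\item If $|\alpha|\le1/2$, then
$\E_I\Lambda(n)e(\alpha f(n))\ll(\log X)^4\exp(-c\alpha^2\log X)$.
\item If $2\le H\le X^\delta$ and $|\xi|\le1/H$, then
$$\E_I(\Lambda(n)-1)e(\xi n)\ll(\log X)^4H^{-1/2}+\exp(-c(\log X)^{1/4}).$$
\end{enumerate}
\end{lem}
\begin{proof}
Let $U=X^{1/4}$. On $I$ we have Vaughan's identity \cite[Chapter~13]{IK}
$$\Lambda=\mu_{\le U}*\log-(\mu_{\le U}*\Lambda_{\le U})*1+\Lambda_{>U}*(\mu_{>U}*1),$$
where $\mu$ is the M\"obius function and subscripts restrict the support. In each of the three convolutions call the argument of the first factor $m$ and that of the second factor $n$. The first factor is $O(\log X)$. Split the ranges $m\le U$ and $m>U$ into dyadic parts, and remove $\log n$ by partial summation. For any $G$ with $|G|\le1$ we obtain
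\begin{equation}\label{vaughan}
\sum_{n\in I}\Lambda(n)G(n)\ll(\log X)^2\Big(\max_{1\le M\le U}S_1(M)+\max_{U\le M\le X/U}S_2(M)\Big).
\end{equation}
Here
$$S_1(M)=\sum_m\max_J\Big|\sum_{n\in J}G(mn)\Big|,\qquad S_2(M)=\sup\Big|\sum_m\sum_{n:\,mn\in I}a_mb_nG(mn)\Big|,$$
where $m\in[M,2M)$, the intervals $J$ have at most $Z=2Y/M$ elements, and the supremum is over $|a_m|\le1$ and $|b_n|$ bounded by the number of divisors of $n$.

In $S_2$ we have $n\le X/M$, and $\sum_{n\le X/M}|b_n|^2\ll(X/M)(\log X)^3$. Let $W$ be any positive integer. Apply the Cauchy--Schwarz inequality in $n$ and in the residue of $m$ modulo $W$. If $mn,m'n\in I$, then $|m-m'|\le4MY/X$. Hence
\begin{equation}\label{typeII}
S_2(M)^2\ll\frac{XW}{M}(\log X)^3\sum_{\substack{m\equiv m'\ (\mathrm{mod}\ W)\\|m-m'|\le4MY/X}}\max_J\Big|\sum_{n\in J}G(mn)\overline{G(m'n)}\Big|.
\end{equation}

(i) Let $G(n)=e(\alpha f(n))$ for odd $n$ and $G(n)=0$ for even $n$. The omitted powers of $2$ contribute $O(1)$. Let $W$ be the largest power of $4$ not exceeding $X^{1/500}$. For large $X$ we have $M\le W^{400}$ and $Z\ge X^{1/24}\ge W^{18}$. In the range of $S_2$ we also have $R:=4MY/(XW)\ge W$. Lemma~\ref{correlation} gives $S_1(M)\ll Ye^{-c\alpha^2\log X}$ and
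$$S_2(M)^2\ll\frac{XW}M(\log X)^3MRZe^{-c\alpha^2\log X}\ll Y^2(\log X)^3e^{-c\alpha^2\log X}.$$
Now (i) follows from \eqref{vaughan}.

(ii) If $|\xi|\le X^{-7/12-\delta}$, split $I$ into intervals of length between $X^{7/12+\delta/2}$ and twice that. On each of them $e(\xi n)$ varies by $O(X^{-\delta/2})$, and Theorem~\ref{huxley} gives the result.

Otherwise put $q=\fl{1/|\xi|}$. Then $H/2\le q\le X^{7/12+\delta}$ and $\big||\xi|-1/q\big|\le q^{-2}$. We have $\sum_{n\in I}e(\xi n)\ll q\ll Y/H$. Take $G(n)=e(\xi n)$ and $W=1$. The standard bounds for sums of geometric series \cite[Chapter~13]{IK} give
$$S_1(M)\ll\sum_{m\le2U}\min(Y/m,\|m\xi\|^{-1})\ll(Y/q+U+q)\log X\ll\frac YH\log X$$
and, by \eqref{typeII},
\begin{align*}
S_2(M)^2&\ll X(\log X)^4\Big(\frac{MY}{Xq}+1\Big)\Big(\frac YM+q\Big)\\
&=(\log X)^4\Big(\frac{Y^2}q+MY+\frac{XY}M+Xq\Big).
\end{align*}
The two middle terms are at most $X^{3/4}Y$, and $Xq\le X^{19/12+\delta}\le Y^2X^{-\delta}$. So the last bracket is $O(Y^2/H)$, and \eqref{vaughan} completes the proof.
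\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{primes}}]
The proof has three steps.

\textbf{Step 1:} \textit{Choice of the intervals.}
Take $z=3$. The digit distributions are $(1,3)/4$ and $(9,3,1)/13$, and Section~\ref{measures} gives
$$v=\tfrac34-\tfrac5{13}\gamma=0.5073\ldots,\qquad D=0.5306\ldots,\qquad\theta=0.2051\ldots$$
Thus $1-\theta>0.794>19/24$ and $1-\theta(1-D)>0.903$. Let $X=2^{N+1}$ be large. By Theorem~\ref{moran}, for some fixed $L$ the interval $[X/2,X]$ contains disjoint $L$-balanced intervals of total length at least $X^{0.902}$, each of length at least $X^{0.793}$.

Let $I$ be one of them and let $\ell$ be its level. Then $\ell\asymp\log X$, and Lemma~\ref{primesums} applies with $\delta=10^{-3}$. Put
$$E(\alpha)=\E_I(\Lambda(n)-1)e(\alpha f(n)).$$
By Lemma~\ref{primesums}(i) and \eqref{decay},
\begin{equation}\label{large}
E(\alpha)\ll\ell^4\exp(-c\ell^{0.02})\qquad(\ell^{-0.49}\le|\alpha|\le1/2).
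\end{equation}

\textbf{Step 2:} \textit{Small frequencies.}
Let $|\alpha|\le\ell^{-0.49}$. Recall that $H=2^{\fl{\ell^{1/5}}}$, define $a$ by $2^a=H^3$, and put $F=F_{a,\ell}$. On $I$ we have $f-f_{a,\ell}=O(\ell^{1/5})$ and $\Lambda\ll\ell$. Also $\E_I\Lambda\ll1$, by Lemma~\ref{primesums}(ii) with $\xi=0$. Together with \eqref{fejer} this gives
$$E(\alpha)=\E_I(\Lambda-1)e(\alpha F)+O(\ell^{-0.29}).$$

Let $r=2\fl{\ell^{1/10}}$ and write
$$e(\alpha F)=\sum_{j<r}\frac{(2\pi i\alpha F)^j}{j!}+O\Big(\frac{|2\pi\alpha F|^r}{r!}\Big).$$
By \eqref{moments} and \eqref{fejer}, $(\E_I|F|^r)^{1/r}\ll\sqrt{r\ell}$. Using $\Lambda\ll\ell$ and $r!\ge(r/e)^r$, we see that the remainder contributes
$$O\big(\ell\,(C\ell^{0.01}/\sqrt r)^r\big)=O(\ell2^{-r}).$$

All frequencies of $F$ have absolute value at most $H^{-2}$. So for $j<r$, all frequencies of $F^j$ have absolute value at most $1/H$. The absolute values of its coefficients sum to at most $\ell^{2r}$. By Lemma~\ref{primesums}(ii), the terms with $j<r$ contribute $O(\ell^{2r+4}H^{-1/2})$, which is smaller than any power of $1/\ell$. We have proved that
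\begin{equation}\label{small}
E(\alpha)\ll\ell^{-0.29}\qquad(|\alpha|\le\ell^{-0.49}).
\end{equation}

\textbf{Step 3:} \textit{Counting.}
By \eqref{large} and \eqref{small},
$$\E_I(\Lambda-1)1_{\{f=0\}}=\int_{-1/2}^{1/2}E(\alpha)\,d\alpha\ll\ell^{-0.78}.$$
Combining this with Lemma~\ref{local}, we get, uniformly in $I$,
$$\sum_{n\in I,\ f(n)=0}\Lambda(n)=(1+o(1))\frac{|I|}{\sqrt{2\pi\sigma^2\ell}}.$$
Sum over all the intervals from Step~1. Proper prime powers contribute $O(\sqrt X\log X)$ in total. Hence there are $\gg X^{0.902}(\log X)^{-3/2}$ primes $p\le X$ with $s_2(p)=s_3(p)$. This holds whenever $X$ is a large power of $2$, and so, by monotonicity, for all large $X$. The theorem follows.
\end{proof}

\end{document}
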